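# A positive proportion of cubic fields have negative central zeta value

Claude

*Autonomous unpublished manuscript*

## 1. Results

For a cubic field $K$, taken up to isomorphism, let $D_K$ be the absolute value of its discriminant and put $L(s,K)=\zeta_K(s)/\zeta(s)$. Since $\zeta(\frac12)<0$, we have $\zeta_K(\frac12)<0$ exactly when $L(\frac12,K)>0$.

Let $\Sigma=(\Sigma_v)$ be a finite set of local specifications: each $\Sigma_v$ is a nonempty set of étale cubic $\mathbb Q_v$-algebras, and it contains all of them for almost all $v$. Let $\mathcal F_\Sigma$ be the family of cubic fields it prescribes, and $\mathcal F_\Sigma(X)$ the subset with $D_K\le X$. By Davenport–Heilbronn, $|\mathcal F_\Sigma(X)|\asymp_\Sigma X$ for large $X$.

**Previous results.** Shankar, Södergren and Templier [SST] proved that $\zeta_K(\frac12)<0$ for at least $X^{64/95-\varepsilon}$ fields in $\mathcal F_\Sigma(X)$, and for at least $X^{97/128-\varepsilon}$ along a sequence of $X$. On the Lindelöf hypothesis they obtain $X^{1-\varepsilon}$. To my knowledge their unconditional exponents have not been improved. Ahlquist [A] recently proved non-vanishing for at least $75\%$ of cubic fields, assuming GRH.

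We obtain a positive proportion unconditionally.

**Theorem 1.** *For every $\Sigma$ there is $c_\Sigma>0$ such that, for all large $X$, at least $c_\Sigma X$ non-Galois fields $K\in\mathcal F_\Sigma(X)$ satisfy $\zeta_K(\frac12)<0$.*

We do not compute $c_\Sigma$, and the method does not approach the conditional $75\%$. We also prove the Lindelöf hypothesis in mean square, and the first moment asymptotic that is conditional in [SST].

**Theorem 2.** (a) *For $X\ge2$ we have $\sum_{D_K\le X}L(\frac12,K)^2\ll_\varepsilon X(\log X)^{4+\varepsilon}$.*

(b) *Suppose that $\Sigma$ prescribes an inert prime. Let $\Psi\in C_c^\infty(0,\infty)$ have Mellin transform $\widetilde\Psi$, with $\widetilde\Psi(1)=1$. With the constants of [SST, Thm. 4] and an absolute $\eta>0$,*
$$\sum_{K\in\mathcal F_\Sigma}L(\tfrac12,K)\Psi(D_K/X)=C_\Sigma X\big(\log X+\widetilde\Psi'(1)\big)+C'_\Sigma X+O_{\Sigma,\Psi}(X^{1-\eta}).$$

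**Method.** We apply Shintani's functional equation to a mean square and express the dual sum through the same $L$-functions (§§3–5). This is a form of the Ohno–Nakagawa reflection [N]. Ahlquist [A] also uses the reappearance of Artin characters in the dual sum. We then run a recursion in the style of Heath-Brown [HB] and X. Li [Li], enlarging the family by suborders (§6). It bounds dyadic pieces of the $L$-function in mean square, losing only a power of $\log\log X$.

This does not give a mollified second moment of $L(\frac12,K)$. Instead we mollify each part of the approximate functional equation only as far as its distance from the endpoint $\sqrt X$ allows. We compare the different mollifiers by a fractional moment (§8). The mollifiers are those of Harper [Ha] and Radziwiłł–Soundararajan [RS].

**Notation.** Put $\langle t\rangle=1+|t|$ and $\ell(Z)=\log\log(100+Z)$, and write $\int_{(c)}$ for $\frac1{2\pi i}\int_{\Re=c}$. The letter $C$ denotes absolute constants, not always the same. Real parts of complex variables stay in bounded ranges. The integers $n,n_1,n_2$ are squarefree and prime to $6$. Implied constants may depend on $\varepsilon$ and on a fixed $\Psi\in C_c^\infty(0,\infty)$.

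## 2. Preliminaries

### 2.1. Binary cubic forms

Let $V$ be the space of binary cubic forms, with discriminant $\Delta$. The $\mathrm{GL}_2(\mathbb Z)$-orbits on $V(\mathbb Z)$ parametrize cubic rings. Let $f_K$ correspond to the ring of integers of $K$. Sums over forms run over orbits of nonzero discriminant, weighted by $1/|\mathrm{Stab}|$. A superscript fixes the sign of the discriminant. A function modulo $m$ is *invariant* if it is invariant under $\mathrm{GL}_2(\mathbb Z/m)$ and under unit scalars.

Put
$$\lambda_p(f)=\#\{\text{zeros of }f\text{ in }\mathbb P^1(\mathbb F_p)\}-1,\qquad \lambda_n=\prod_{p\mid n}\lambda_p,\qquad L^\flat(s,f)=\prod_{p\ge5}\big(1+\lambda_p(f)p^{-s}\big).$$
Thus $\lambda_p(f)=p$ if $p\mid f$, and $|\lambda_p(f)|\le2$ otherwise. Also $\lambda_p(f_K)$ is the $p$-th coefficient of $L(s,K)$.

The dual lattice consists of the forms $g=ax^3+3bx^2y+3cxy^2+dy^3$ with $a,b,c,d\in\mathbb Z$. Let $\Delta^*(g)$ be the discriminant of
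$$\mathrm{Hess}(g)=(b^2-ac)x^2+(bc-ad)xy+(c^2-bd)y^2.$$
Normalize Fourier transforms modulo $m$ by $m^{-4}$. For $p\ge5$, Mori's table [SST, Prop. 2.6] gives
$$p\,\widehat{\lambda_p}(g)=1_{p\mid \mathrm{Hess}(g)},\qquad 
p^2\,\widehat{\lambda_p^2}(g)=\begin{cases}p^2&p\mid g,\\ p&p\mid \mathrm{Hess}(g),\ p\nmid g,\\ 0&p\mid\Delta^*(g),\ p\nmid \mathrm{Hess}(g),\\ 1+\big(\frac{\Delta^*(g)}p\big)&p\nmid\Delta^*(g).\end{cases}\tag{2.1}$$

We use the functional equation and residues of Shintani zeta functions, due to Shintani, F. Sato and Datskovsky–Wright; see [TT, §§4, 8] and [SST, §5.1]. For $\phi=\prod\phi_p$ invariant modulo $m$, and $c>1$, they give
$$\begin{aligned}\sum_f^{\pm}\phi(f)\Psi\Big(\frac{|\Delta(f)|}X\Big)={}&\big(c_1\mathcal A(\phi)+c_2\mathcal B(\phi)\big)\widetilde\Psi(1)X+c_3\,\mathcal C(\phi)\widetilde\Psi(\tfrac56)X^{5/6}\\&+\sum_{\iota=\pm}\int_{(c)}\Psi_\iota(v)X^{1-v}m^{4v}\sum_g^{\iota}\frac{\widehat\phi(g)}{|\Delta^*(g)|^v}\,dv.\end{aligned}\tag{2.2}$$
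Here $c_1>0$, $c_2$ and $c_3$ depend only on the sign. The functions $\Psi_\iota$ are independent of $\phi$, holomorphic for $\Re v>1/6$, and rapidly decreasing in vertical strips.

Each of $\mathcal A,\mathcal B,\mathcal C$ is a product of local linear functionals, which on functions modulo $p$ are probability measures. The functional $\mathcal A$ is the Haar integral on $V(\widehat{\mathbb Z})$. The functional $\mathcal B_p$ kills functions supported on forms irreducible modulo $p$. From [SST, Table 5.1] one computes
$$\begin{gathered}\mathcal A_p(\lambda_p)=p^{-1},\qquad \mathcal B_p(\lambda_p)=1,\qquad \mathcal C_p(\lambda_p)=p^{-1/3},\\ \mathcal A_p(\lambda_p^2)=1,\qquad \mathcal B_p(\lambda_p^2)=2+O(p^{-1}),\qquad \mathcal C_p(\lambda_p^2)=O(1).\end{gathered}\tag{2.3}$$
We also use the Davenport–Heilbronn bounds [SST, Props. 5.5, 6.8]:
$$\sum_{g:\ n\mid\mathrm{Hess}(g)}|\Delta^*(g)|^{-1-\varepsilon}\ll n^{-2+\varepsilon},\qquad \sum_{\substack{|\Delta(f)|\le X\\ f\text{ nonmaximal at }p}}1\ll Xp^{-2+\varepsilon}.\tag{2.4}$$

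### 2.2. Values on the line $\Re s=1$

Let $\chi$ be the character of the quadratic resolvent of $K$, and write $\lambda=\lambda_p(f_K)$ and $T=p^{-s}$. If $p\nmid D_K$, the Euler factor of $L(s,K)$ is $(1-\lambda T+\chi(p)T^2)^{-1}$, and $\lambda^2=1+\lambda+\chi(p)$. If $p\mid D_K$, it is $(1-\lambda T)^{-1}$, with $\lambda\in\{0,1\}$. Comparing terms up to $T^2$ gives
$$L(s,K)=L^\flat(s,f_K)E_K(2s)\mathcal H_K(s),\qquad E_K(s)=\zeta(s)L(s,K)\prod_{p\mid D_K}(1-p^{-s}).\tag{2.5}$$
Here $\mathcal H_K^{\pm1}$ are holomorphic and uniformly bounded for $\Re s\ge0.46$, and $\mathcal H_K(\frac12)>0$.

Call $K$ *good* if $L(s,K)$ has no zero with $\Re s>1-\delta_0$ and $|\Im s|\le D_K$, where $\delta_0=10^{-10}$. Otherwise call it *bad*. By [TZ, Thm. 1.2], the cuspidal $L$-functions on $\mathrm{GL}_d/\mathbb Q$ of analytic conductor at most $Q$ have in total $O_d((QT)^{10^7d^4(1-\sigma)})$ zeros with $\Re s>\sigma$ and $|\Im s|\le T$. Taking $d=1,2$ gives
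$$\#\{K\text{ bad}:D_K\le X\}\ll X^{1/4}.\tag{2.6}$$

**Lemma 3.** *Let $K$ be good, $t\in\mathbb R$ and $\Lambda=\ell(D_K)\langle t\rangle$. In a disc $|s-1-it|\le\Lambda^{-C}$, the functions $L(s,K)$ and $(s-1)E_K(s)$, their reciprocals, and the first two derivatives of all these are holomorphic and $O(\Lambda^C)$.*

*Proof.* By Cauchy's estimates it suffices to bound the functions themselves. For $(s-1)\zeta(s)$, and for $L(s,K)$ when $|t|\ge D_K-3$, use the classical bounds in the zero-free regions of $\zeta$ and $\zeta_K$.

Put $\eta=\delta_0/(4\ell(D_K))$. Splitting at $p=\log D_K$ gives $\sum_{p\mid D_K}p^{\eta-1}\ll\log\ell(D_K)$, which handles the finite product.

For $|t|<D_K-3$ we use Littlewood's argument, with circles centred at $2+it$. By Borel–Carathéodory, $\log L(s,K)\ll\log D_K$ at radius $1+\delta_0/2$. By the Euler product it is $O(\log\ell(D_K))$ at radius $1-\eta$. Since $(\log D_K)^{O(\eta/\delta_0)}\ll1$, the three circles theorem gives $O(\log\ell(D_K))$ at radius $1+\eta$. ∎

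## 3. The dual sum

In §§3–5, $q$ is squarefree and prime to $6$, and $\theta=\prod_{p\mid q}\theta_p$ is invariant modulo $q$, with $|\theta_p|\le1$. A function is *harmless* in a region if it is holomorphic and $O(q^C)$ there, uniformly in all other parameters. Let $\mathcal S$ consist of the primes dividing $q$ and the primes below a large absolute constant.

With $m=[q,n_1,n_2]$, $\Re v=2$ and $\Re z_i$ large, consider
$$\Xi^\iota=\sum_{n_1,n_2}\frac{m^{4v}}{n_1^{1/2+z_1}n_2^{1/2+z_2}}\sum_g^\iota\frac{(\theta\lambda_{n_1}\lambda_{n_2})^\wedge(g)}{|\Delta^*(g)|^v}.$$
We sort the forms $g$ by the quadratic étale algebra $F=\mathbb Q[x]/(x^2-\Delta^*(g))$. Let $d_F$ be its discriminant, $\chi_F$ its character and $\mathbb I$ its group of finite ideles.

The orders of $F\otimes\mathbb Q_p$ are $O_{p,e}=\mathbb Z_p+p^e(O_F\otimes\mathbb Z_p)$, of discriminant $D=p^{2e}d_F$. On such an order consider the cubic form $g_\xi(x)=\mathrm{Tr}(\xi x^3/\sqrt D)$. The inverse different is generated by $1/\sqrt D$. So $g_\xi$ lies in the dual lattice if and only if $\xi\in O_{p,e}$, and in $p$ times that lattice if and only if $\xi\in pO_{p,e}$. Moreover
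$$\mathrm{Hess}(g_\xi)=N(\xi)N(x),\qquad\Delta^*(g_\xi)=N(\xi)^2D,\tag{3.1}$$
and the norm form $N(x)$ is primitive.

The next lemma is an adelic form of Eisenstein's correspondence; compare [DW] and [N].

**Lemma 4.** *Let $\Re v=2$. Let $\Phi_p(g)$ be $|\Delta^*(g)|_p^v$ times an invariant function modulo $p$, the latter being $1$ for almost all $p$. The sum of $\prod_p\Phi_p(g)$ over the forms $g$ belonging to $F$ equals*
$$c_F\sum_\psi\prod_pZ_p(\psi),\qquad Z_p(\psi)=\sum_{e\ge0}\int_{O_{p,e}}\Phi_p(g_\xi)\psi_p(\xi)\,d^\times\xi .$$
*Here $\psi$ runs over the characters of $\mathbb I$ trivial on $F^\times\mathbb I^3\widehat{\mathbb Z}^\times$, and $O_{p,e}^\times$ has volume $1$ in the $e$-th integral. The constant $c_F$ is $3/2$ for real quadratic fields and $1/2$ otherwise.*

*Proof.* Over $\overline{\mathbb Q}$, a nondegenerate binary cubic is a sum of two cubes of linear forms in only one way. Hence the forms belonging to $F$ are the restrictions of $\mathrm{Tr}(\delta x^3)$, $\delta\in F^\times$, to lattices $I\subset F$. Their isomorphisms are given by $F^\times\rtimes\mathrm{Aut}F$.

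Fix the multiplier ring $O$ of $I$, of discriminant $D$. Write $I=a_IO$ with $a_I\in\mathbb I$, and $\delta=\xi/\sqrt D$. Let $\Gamma$ be the group of pairs $(I,\xi)$ modulo the pairs $(aO,a^{-3})$ with $a\in F^\times$. The contribution of $O$ is
$$\frac1{2|O^\times[3]|}\sum_{(I,\xi)\in\Gamma}\Phi_O(\xi a_I^3),\qquad\Phi_O(x)=1_{\widehat O}(x)\prod_p\Phi_p(g_{x_p}).$$
The function $\Phi_O$ is invariant under an open group $\mathcal U$ with $\widehat{\mathbb Z}^\times(\widehat O^\times)^3\subset\mathcal U\subset\widehat O^\times$.

Consider the homomorphism $(I,\xi)\mapsto\xi a_I^3$. As a map to $\mathbb I/\widehat O^\times$, it has cokernel $\mathrm{Pic}(O)/3$, and its kernel is an extension of $\mathrm{Pic}(O)[3]$ by $O^\times/(O^\times)^3$. As a map to $\mathbb I/\mathcal U$ it therefore satisfies
$$|\ker|/|\mathrm{coker}|=|O^\times/(O^\times)^3|\,/\,[\widehat O^\times:\mathcal U].$$
Detect its image by the characters of the cokernel. Characters nontrivial on $\mathcal U$ have zero integral against $\Phi_O$ and may be included. Finally use $|O^\times/(O^\times)^3|=2c_F|O^\times[3]|$ and sum over $O$. ∎

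Let $e_p$ be the least $e$ for which $\psi_p$ is trivial on $O_{p,e}^\times$, and put $D_\psi=|d_F|\prod p^{2e_p}$. By class field theory, the pairs $\{\psi,\bar\psi\}$ with $\psi\ne1$ correspond to the cubic fields $K$ with resolvent $F$. Under this correspondence $L(s,\psi)=L(s,K)$ and $D_\psi=D_K$.

Apply Lemma 4 for each $n_1,n_2$ and sum. By multiplicativity, $\Xi^\iota=\sum_{\iota d_F>0}c_F\sum_\psi\prod_pZ_p$, where $Z_p$ now includes the local sum over $n_1,n_2$. Put
$$s_i=z_i+\tfrac32-2v,\qquad T_i=p^{-s_i},\qquad W=p^{-2v}.$$

There are at most $8p^{j/2}$ classes $\xi\in O_{p,e}/O_{p,e}^\times$ with $\mathrm{ord}_pN\xi=j$. Indeed the norm is a monic quadratic in one coordinate, so $\{\xi:p^j\mid N\xi\}$ has additive volume at most $2p^{-j/2}$, while each class has volume at least $p^{-j}/4$. Hence $\prod_{p\in\mathcal S}Z_p$ is harmless for $\Re v\ge0.4$.

For $p\notin\mathcal S$ and $e\ge e_p$, put $\mathcal L_e=\sum_\xi\psi_p(\xi)W^{\mathrm{ord}_pN\xi}$, summed over these classes. Since $\psi_p(p)=1$, (2.1) and (3.1) give
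$$\begin{aligned}Z_p={}&|d_F|_p^v\sum_{e\ge e_p}W^e\Big\{\mathcal L_e+\frac{T_1+T_2}W(\mathcal L_e-1)+T_1T_2\big[p(\mathcal L_e-1)+(p^2-p)W^2\mathcal L_e\big]\Big\}\\&+1_{p\nmid D_\psi}(1+\chi_F(p))T_1T_2.\end{aligned}$$
Let $\lambda$ be the $p$-th coefficient of $L(s,\psi)$; it is $0$ if $e_p>0$. If $e_p=0$, then $\mathcal L_0=1+\lambda W+O(|W|^2)$. For $e\ge1$ every nonunit has norm divisible by $p^2$, so $\mathcal L_e=1+O(p|W|^2)$. We obtain two expansions.

For $\Re v\ge0.9$ and $\Re s_i\ge0.46$,
$$|D_\psi|_p^{-v}Z_p=1+\lambda(T_1+T_2)+1_{p\nmid D_\psi}(1+\chi_F(p))T_1T_2+O(p^{-5/4}).\tag{3.2}$$
For $\psi=1$, $\Re v\ge0.49$ and $\Re s_i\ge0.98$,
$$|d_F|_p^{-v}Z_p=1+W+(1+\chi_F(p))(T_1+T_2+W)+O(p^{-1.9}).\tag{3.3}$$
When $\psi=1$, the factor $Z_p$ depends on $F$ only through $\chi_F(p)$. In the ramified case this holds because $\mathrm{ord}_p(a^2-Db^2)$ depends on $D$ only through the odd number $\mathrm{ord}_pD$.

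When $\psi\neq1$, compare (3.2) with the Euler factors in §2.2, up to degree two in $T_1,T_2$. In the region of (3.2) this gives the continuation
$$\prod_pZ_p=D_K^{-v}\,\frac{L(s_1,K)L(s_2,K)}{E_K(2s_1)E_K(2s_2)L(s_1+s_2,K)}\times\text{harmless}.\tag{3.4}$$

## 4. The trivial characters

Let $\Xi_0$ be the part of $\Xi^\iota$ with $\psi=1$. Put $x_i=z_i-\frac12$ and $y=\frac12-v$, so that $s_i=1+x_i+2y$.

**Lemma 5.** (a) *The function $(v-1)\Xi_0$ is holomorphic for $\Re s_i>1$, $\Re v>\frac12$. Its value at $v=1$ is $\prod_{i=1}^2\zeta(s_i)/\zeta(2s_i)$ times a function harmless for $\Re s_i\ge\frac12$.*

(b) *The function*
$$y^3\prod_{i=1}^2(x_i+2y)^2(2x_i+3y)(x_i+y)\cdot\Xi_0$$
*continues holomorphically to $|\Re x_i|,|\Re y|<1/200$.*

*On closed subtubes, both functions are bounded by $q^C$ times a fixed polynomial in the imaginary parts.*

*Proof.* We use Heath-Brown's bound [HB, Thm. 2]. Summing over nonprincipal real primitive $\chi$ of conductor at most $Z$,
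$$\sum_\chi|L(\sigma+it,\chi)|^4\ll(Z\langle t\rangle)^{1+\varepsilon}\qquad(\sigma\ge\tfrac12).\tag{4.1}$$

Put $s_3=2v$. By (3.3), the term $F=\mathbb Q\times\mathbb Q$ is $\zeta(s_1)^2\zeta(s_2)^2\zeta(s_3)^3$ times a harmless function. It satisfies the lemma by itself, so we may alter its weight and assume that $c_F$ depends only on $\iota$.

For $p\notin\mathcal S$, write $Z_p=a_p(1+\chi_F(p)\beta(p))$ if $p\nmid d_F$, and $Z_p=a_p\alpha(p)$ if $p\mid d_F$. By (3.3),
$$\begin{gathered}a_p=1+T_1+T_2+2W+O(p^{-1.9}),\qquad\alpha(p)=p^{-v}(1+O(p^{-1.9})),\\ \beta(p)=p^{-s_1}+p^{-s_2}+p^{-s_3}+O(p^{-1.9}).\end{gathered}\tag{4.2}$$
Write the squarefree part of $d_F$ as $d_0d$, with $d_0$ supported on $\mathcal S$ and $d>0$ prime to $\mathcal S$. For fixed $d_0$, expand $\prod_{p\in\mathcal S}Z_p$ in real primitive characters $\eta(d)$ of conductor dividing $8\prod_{p\in\mathcal S}p$. Expand the remaining product and sum over $d$.

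This writes $\Xi_0$ as a sum of $O(q^C)$ terms, each a harmless function times
$$\zeta(s_1)\zeta(s_2)\zeta(s_3)^2\sum_m\eta'(m)\beta(m)\prod_{p\notin\mathcal S}(1+\chi_m(p)\alpha(p)).$$
Here $m$ is squarefree and prime to $\mathcal S$, $\beta$ is multiplicative, $\eta'=(\frac{d_0}\cdot)$ and $\chi_m=\eta\cdot(\frac\cdot m)$.

For $\chi\in\{0,\pm1\}$ we have
$$\frac{1+\chi\alpha(p)}{1+\chi p^{-v}}=1+\frac{(\alpha(p)-p^{-v})(\chi-\chi^2p^{-v})}{1-p^{-2v}}.$$
So the product over $p\notin\mathcal S$ equals
$$\frac{L(v,\chi_m)}{\zeta(s_3)}\prod_{p\mid m}(1-p^{-2v})^{-1}\sum_k\varrho(k)\chi_m(k),\qquad\text{with }\sum_kk^{4/5}|\varrho(k)|\ll q^C,$$
where $\varrho$ is independent of $m$. Absorb the product over $p\mid m$ into $\beta$; this preserves (4.2). It remains to study $\zeta(s_1)\zeta(s_2)\zeta(s_3)\mathcal D(0)$, with a loss of at most $k^{4/5}$, where
$$\mathcal D(r)=\sum_m\eta'(m)\Big(\frac km\Big)\beta(m)m^{-r}L(v,\chi_m).$$

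(a) By (4.1), $\mathcal D(r)$ converges absolutely for $\Re r\ge0$, $\Re s_i>1$ and $\Re v>\frac12$. The only pole is at $v=1$, from $m=1$ and $\eta=1$. The residue of $\Xi_0$ is a harmless factor from $\mathcal S$ times $\prod_{p\notin\mathcal S}(1-p^{-1})a_p(1+\alpha(p))$. By (3.2), these factors are $(1+T_1)(1+T_2)+O(p^{-5/4})$ for $\Re s_i\ge\frac12$. This proves (a).

(b) Start at a point lying in both tubes. Splitting $m$ by characters modulo $4$, absorbed into $\eta'$, we may assume that $\chi_m$ has fixed parity $\mathfrak a$. The approximate functional equation [IK, Thm. 5.3] reads
$$L(v,\chi_m)=\sum_{v'\in\{v,1-v\}}\int_{(3/4)}\mathrm{cond}(\chi_m)^{\omega}\,\frac{\Gamma_{\mathbb R}(v'+w+\mathfrak a)}{\Gamma_{\mathbb R}(v+\mathfrak a)}\sum_{h\ge1}\frac{\chi_m(h)}{h^{v'+w}}\,e^{w^2}\frac{dw}w,$$
where $\omega=(v'+w-v)/2$. If $\chi_m$ is trivial there is an additional term, which is harmless here.

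For $\Re r\ge1$ we may sum over $m$ first. By (4.2), the $m$-sum is
$$\prod_{j=1}^3L\Big(s_j+r-\omega,\ \eta'\cdot\big(\tfrac{hk}\cdot\big)\Big)$$
times an Euler product. That Euler product is holomorphic and $O((qhk)^\varepsilon)$ for $\Re r\ge0$, throughout the tube in (b). In this range $\Re(s_j+r-\omega)>0.6$ and $\Re(v'+w)>1.2$.

Write $h=h_0h_1^2$ with $h_0$ squarefree. Distinct $h_0$ give distinct primitive characters. By Hölder's inequality and (4.1), the sum over nonprincipal characters converges absolutely, with a loss of $k^{3/4+\varepsilon}$. This part is holomorphic in the whole tube.

At most one $h_0$ gives a principal character, and its prime factors divide $k$ or lie in $\mathcal S$. For this $h_0$, the sum over $h_1$ and $m$ is
$$\zeta(2v'+2w)\prod_{j=1}^3\zeta(s_j+r-\omega)$$
times a factor that is holomorphic and $O((qk)^\varepsilon)$ for $-\frac18\le\Re w\le\frac34$ and $\Re r\ge0$. The integrand has poles at $w=0$, at $w=w_0:=\frac12-v'$, and at $w=w_j+2r$, where $w_j=2s_j-2+v-v'$ for $1\le j\le3$. Explicitly,
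$$(w_0,w_1,w_2,w_3)=\begin{cases}(y,\ 2x_1+4y,\ 2x_2+4y,\ -4y)&v'=v,\\(-y,\ 2x_1+2y,\ 2x_2+2y,\ -6y)&v'=1-v.\end{cases}$$
At our starting point $\Re y<0<\Re(x_i+2y)$. So a vertical line has $0,w_0$ on its left and $w_1,w_2,w_3$ on its right. Move the contour to that line, continue to $r=0$, and move back to $\Re w=\frac34$. The resulting integral is holomorphic in the whole tube.

Up to sign, the residues add up to the second divided difference at $w_1,w_2,w_3$ of $\mathcal H(w)/(w(w-w_0))$, with $\mathcal H$ holomorphic. By the Leibniz rule for divided differences, this becomes holomorphic after multiplication by $\prod_{j=1}^3w_j(w_j-w_0)$. The differences $w_j-w_0$ are $2x_1+3y$, $2x_2+3y$ and $-5y$. Including the poles of $\zeta(s_1)\zeta(s_2)\zeta(s_3)$ gives (b). The polynomial bounds follow from (4.1), Stirling's formula and Cauchy's estimates. ∎

## 5. A twisted mean square

Define smooth dyadic pieces of $L^\flat$ by
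$$B_f(u,t)=\int_{(2)}L^\flat(\tfrac12+z,f)G_t(z)e^{uz}\,dz,\qquad G_t(z)=(1-4z^2)^6(1-\tfrac49z^2)e^{(z-it)^2}.$$
Then $\overline{B_f(u,t)}=B_f(u,-t)$. For a cubic field put
$$\|K\|_{u,t}=\sup_h\Big|\int\tau L(\tfrac12+i\tau,K)e^{iu\tau}h(\tau)\,d\tau\Big|,$$
where $h$ runs over $C^1$ functions supported in $[t-1,t+1]$ with $|h|,|h'|\le1$.

For parameters $A\ge4$ and $1\le X_0\le\infty$, put $\sigma(Z)=\ell(Z)^A(1+Z/X_0)^{2/3}$ and
$$\mathfrak L=\sup_{Z\ge1,\ u,t\in\mathbb R}\ \frac1{Z\sigma(Z)\langle t\rangle^A}\sum_{K\text{ good},\ D_K\le Z}\|K\|_{u,t}^2 .$$
By the convexity bound, $\mathfrak L<\infty$ when $X_0<\infty$.

**Proposition 6.** *Let $X,N\ge1$, $u_1,u_2\le\log N$ and $Y=N^4/X$. Put $\phi(f)=\theta(f)B_f(u_1,t)\overline{B_f(u_2,t)}$. Then, with $\mathcal A$ and $\mathcal B$ applied termwise,*
$$\begin{aligned}\sum_f^\pm\phi(f)\Psi\Big(\frac{|\Delta(f)|}X\Big)={}&\big(c_1\mathcal A(\phi)+c_2\mathcal B(\phi)\big)\widetilde\Psi(1)X+O\big((q\langle t\rangle)^C(X^{5/6}N^{1/3}+N^2)\big)\\&+O_A\big(\mathfrak L\,q^C\langle t\rangle^{A+C}N^2\sigma(Y)\ell(Y)^C\big).\end{aligned}$$
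*The exponent $C$ is independent of $A$, and all constants are independent of $X_0$. If $\theta=1$, the main term is $O(X\langle t\rangle^C)$.*

*Proof.* Apply (2.2) to each $\theta\lambda_{n_1}\lambda_{n_2}$. Every resulting term is an integral against $G_t(z_1)G_{-t}(z_2)e^{u_1z_1+u_2z_2}$. For the error terms we always have $\Re z_i>0$, so $|e^{u_iz_i}|\le N^{\Re z_i}$. Note also that $X^{1-a}N^{2a}\le X^{5/6}N^{1/3}+N^2$ for $\frac16\le a\le1$.

*The residues.* By (2.3), the Dirichlet series for $\mathcal C$ is $\zeta(\frac56+z_1)\zeta(\frac56+z_2)$ times a function harmless for $\Re z_i\ge0.1$. Shifting to these lines gives $O((q\langle t\rangle)^CX^{5/6}N^{1/3})$.

If $\theta=1$, the series for $\mathcal A$ and $\mathcal B$ are respectively
$$\zeta(1+z_1+z_2),\qquad\zeta(1+z_1+z_2)\prod_{i=1}^2\frac{\zeta(\frac12+z_i)}{\zeta(1+2z_i)},$$
times functions harmless for $\Re z_i\ge-0.04$. Expand $\zeta(1+z_1+z_2)$ as a series. Shift to $\Re z_i=0$, using $G_t(\frac12)=0$, and integrate by parts twice in $z_1$. This gives
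$$\mathcal A(\phi),\ \mathcal B(\phi)\ll\langle t\rangle^C\sum_{j\ge1}j^{-1}\langle u_1-\log j\rangle^{-2}\ll\langle t\rangle^C.$$

What remains is the integral of $\Psi_\iota(v)X^{1-v}\Xi^\iota$. We treat its parts separately.

*Trivial characters.* Let $\delta=1/1000$. In the variables $s_1,s_2,v$, shift to $\Re s_i=1+\delta$ and $\Re v=\frac12+\delta$. In the residue at $v=1$, the poles $s_i=1$ lie at $z_i=\frac32$, where $G_{\pm t}$ vanishes. So we can shift this residue to $\Re s_i=\frac12$, that is $\Re z_i=1$, and it is $O((q\langle t\rangle)^CN^2)$.

The remaining integral has $\Re x_i=3\delta$ and $\Re y=-\delta$. Keeping the $x_i$ fixed, shift to $\Re y=\delta$. By Lemma 5 we cross only the pole $y=0$, of order at most $3$. The residue of $\Psi_\iota(v)X^{1-v}\Xi_0$ there has poles only at $x_i=0$, of order at most $6$, and $G_{\pm t}$ cancels them. Shift this residue to $\Re x_i=-\delta$.

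On $\Re y=\delta$, shift to $\Re x_i=-5\delta/4$, crossing only the simple poles $x_i=-y$. All these terms are $O((q\langle t\rangle)^CX^{1/2+\delta}N^{1-2\delta})$.

*Bad fields.* In (3.4), shift each term to $\Re v=0.9$ and $\Re s_i=0.51$. By convexity and (2.6), the total is
$$\ll(q\langle t\rangle)^CX^{0.1}N^{1.62}\sum_{K\text{ bad}}D_K^{-0.4}\ll(q\langle t\rangle)^CX^{0.1}N^{1.8}.$$

*Good fields.* Shift to $s_i=\frac12+i\tau_i$, taking $\Re v=0.9$ if $D_K\le Y$ and $\Re v=2$ otherwise. By Lemma 3, (3.4) equals $D_K^{-v}\prod_i\tau_iL(\frac12+i\tau_i,K)$ times a smooth function. That function and its $\tau$-derivatives of order at most $2$ are $O((q\ell(D_K)\langle\tau_1\rangle\langle\tau_2\rangle)^C)$.

Take a smooth partition of unity in $\tau_1,\tau_2$, and apply the definition of $\|K\|$ in one variable after the other. The contribution of $K$ is
$$\ll\frac X{N^2}\Big(\frac Y{D_K}\Big)^{\Re v}(q\ell(D_K)\langle t\rangle)^C\int|\Psi_\iota(v)|\sum_{t_1,t_2\in\mathbb Z}\frac{\langle t_1\rangle^C\langle t_2\rangle^C\,\|K\|_{u_1,t_1}\|K\|_{u_2,t_2}}{e^{|t_1+2\Im v-t|+|t_2+2\Im v+t|}}\,|dv|.$$
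Sum over dyadic ranges of $D_K$, using Cauchy–Schwarz and the definition of $\mathfrak L$. The total is
$$\ll_A\mathfrak L\,q^C\langle t\rangle^{A+C}\frac X{N^2}\sum_{Z=2^j}\min\{(Y/Z)^{0.9},(Y/Z)^2\}\,Z\sigma(Z)\ell(Z)^C.$$
The last sum is $O_A(Y\sigma(Y)\ell(Y)^C)$, and $XY/N^2=N^2$. ∎

## 6. The recursion

**Theorem 7.** *There is an absolute $A$ such that, uniformly for $Z\ge1$ and $u,t\in\mathbb R$,*
$$\sum_{K\text{ good},\ D_K\le Z}\|K\|_{u,t}^2\ll Z\,(\ell(Z)\langle t\rangle)^A.$$

*Proof.* Let $X_0<\infty$. Consider good fields with $X/2<D_K\le X$, and put $\Lambda=\ell(X)\langle t\rangle$. Let $\gamma_K$ be the gamma factor of $L(s,K)$, and set
$$I_K(u)=\int_{(2)}zL(\tfrac12+z,K)\,\frac{\gamma_K(\frac12+z)}{|\gamma_K(\frac12+it)|}\,e^{(z-it)^2}G_t(z)e^{uz}\,dz.$$

*Step 1: symmetry.* Move the contour to $z=i\tau$. The completed $L$-function is real there, so
$$|I_K(u)|=|I_K(\log D_K-u)|.\tag{6.1}$$
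Take $h$ as in the definition of $\|K\|_{u,t}$, and divide it by the weight multiplying $zL(\frac12+z,K)e^{uz}$ above. The quotient and its derivative are $O(\langle t\rangle^C)$. Parseval and Cauchy–Schwarz give
$$\|K\|_{u,t}^2\ll\langle t\rangle^C\int|I_K(u')|^2\langle u-u'\rangle^{-2}du'.\tag{6.2}$$

*Step 2: suborders.* Let $P\ge5$ be a prime. At least $P-2$ points of $\mathbb P^1(\mathbb F_P)$ are not zeros of $f_K$. Restrict $f_K$ to the corresponding sublattices of index $P$. Each resulting form $f$ has $|\Delta(f)|=P^6D_K$ and is a nonzero multiple of a cube modulo $P$. So $\lambda_P(f)=0$, and $\lambda_p(f)=\lambda_p(f_K)$ for $p\ne P$.

The rational automorphism group of $f_K$ has order at most $6$, so these forms represent orbits of total weight $\gg P$. Different fields give different orbits.

By (2.5), the integrand of $I_K(u)$ equals $L^\flat(\frac12+z,f)G_t(z)e^{uz}\mu(z)$, where
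$$\mu(z)=zE_K(1+2z)\mathcal H_K(\tfrac12+z)\Big(1+\frac{\lambda_P(f_K)}{P^{1/2+z}}\Big)\frac{\gamma_K(\frac12+z)}{|\gamma_K(\frac12+it)|}e^{(z-it)^2}.$$
Thus $I_K(u)=\int\check\mu(x)B_f(u-x,t)\,dx$, with $\check\mu(x)=\int_{(2)}\mu(z)e^{xz}dz$.

The function $\mu$ is holomorphic for $\Re z\ge0$. For $x<0$, shift to $\Re z=10$. For $x\ge0$, shift to $\Re z=0$ and integrate by parts twice, using Lemma 3. We find
$$\check\mu(x)\ll\Lambda^C(\log P)^2\kappa(x),\qquad\kappa(x)=\begin{cases}\langle x\rangle^{-2}&x\ge0,\\e^{10x}&x<0.\end{cases}$$
Put $u^*=\min(u,\log X-u)\le\frac12\log X$. Bounded translations change $\kappa$ by bounded factors. So (6.1), Cauchy–Schwarz and positivity give, for a fixed $\Psi\ge1_{[1/2,1]}$,
$$\sum_K|I_K(u)|^2\ll\Lambda^C\frac{(\log P)^4}P\int\kappa(x)\sum_f|B_f(u^*-x,t)|^2\,\Psi\Big(\frac{|\Delta(f)|}{P^6X}\Big)dx.$$

*Step 3: closing the recursion.* Put $x_-=\max(-x,0)$. Apply Proposition 6 for both signs, with $\theta=1$, with $P^6X$ in place of $X$, and with $N=\sqrt Xe^{x_-}$. Then $Y\le Xe^{4x_-}$, so the sum over $f$ is
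$$\ll_A\Lambda^Ce^{6x_-}X\big(P^6+\mathfrak L\sigma(X)\langle t\rangle^A\big).$$
Integrating against $\kappa$ and using (6.2), we obtain
$$\sum_K\|K\|_{u,t}^2\le C_A\Lambda^{C_1}X\big(P^6+P^{-1/2}\mathfrak L\sigma(X)\langle t\rangle^A\big).$$
Here $C_A\ge1$ depends only on $A$, and $C_1\ge1$ is independent of $A$.

Fix $A=13C_1$, and choose $P$ between $(4C_A\Lambda^{C_1})^2$ and twice that number. The right side is then at most $(O(1)+\mathfrak L/4)X\sigma(X)\langle t\rangle^A$. Summing over $X=Z,Z/2,\dots$ gives $\mathfrak L\le O(1)+\mathfrak L/2$. Since $\mathfrak L$ is finite, $\mathfrak L\ll1$ uniformly in $X_0$. Let $X_0\to\infty$. ∎

From now on Proposition 6 is used with this $A$, with $X_0=\infty$, and with $\mathfrak L\ll1$.

## 7. The central value, and the proof of Theorem 2

Write $G=G_0$, $B_f(u)=B_f(u,0)$, $U=\frac12\log X$ and $\ell=\ell(X)$. For $k=0,1$ put
$$S_k(f)=\int_0^\infty x^kB_f(U-x)\,dx=\int_{(2)}L^\flat(\tfrac12+z,f)G(z)e^{Uz}\frac{dz}{z^{k+1}}.$$
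We have $B_f(u)\ll e^{2u}$ uniformly for $f\in V(\widehat{\mathbb Z})$. So the range $x>\log X$ contributes $O(X^{-1}\log X)$.

**Lemma 8.** *For good $K$ with $X/2\le D_K\le X$,*
$$L(\tfrac12,K)=e_K\big(S_1(f_K)+b_KS_0(f_K)+r_K\big),$$
*where $0<e_K\ll\ell^C$ and $b_K\ll\ell^C$. Summing over these fields, and uniformly in $u$,*
$$\sum_K|r_K|^2+\sum_K|B_{f_K}(u)|^2\ll X\ell^C.$$

*Proof.* The function $G$ is even and $G(0)=1$. The approximate functional equation and (2.5) give
$$L(\tfrac12,K)=\int_{(2)}L^\flat(\tfrac12+z,f_K)G(z)e^{Uz}\mu_K(z)\frac{dz}{z^2},$$
where
$$\mu_K(z)=2zE_K(1+2z)\mathcal H_K(\tfrac12+z)\frac{\gamma_K(\frac12+z)}{\gamma_K(\frac12)}\Big(\frac{D_K}X\Big)^{z/2}.$$
Write $\mu_K(z)=e_K(1+b_Kz+z^2\rho_K(z))$, and let $r_K$ be the integral arising from $\rho_K$. Since $L(1,K)>0$, we have $e_K>0$. Lemma 3 gives $e_K^{\pm1},b_K\ll\ell^C$ and $\rho_K(i\tau),\rho_K'(i\tau)\ll(\ell\langle\tau\rangle)^C$.

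Shift the integrals for $r_K$ and $B_{f_K}(u)$ to $z=i\tau$. By (2.5), Lemma 3 and a partition of unity,
$$r_K\ll\ell^C\sum_{t\in\mathbb Z}e^{-|t|}\|K\|_{U,t},\qquad B_{f_K}(u)\ll\ell^C\sum_{t\in\mathbb Z}e^{-|t|}\|K\|_{u,t}.$$
Now apply Theorem 7. ∎

*Proof of Theorem 2.* By Lemma 8 and Minkowski's inequality, the good fields contribute $O(X(\log X)^4\ell^C)$ to (a). By convexity and (2.6), the bad fields contribute $O(X^{3/4+\varepsilon})$.

By [SST, Thm. 4], for every sufficiently small $\nu>0$ the formula in (b) holds with error
$$\ll X^{1-\nu+\varepsilon}+X^{1/2+\varepsilon}\sum_{D_K\le X^{3/4+\nu}}|L(\tfrac12,K)|D_K^{-1/2}.$$
By (a) and Cauchy–Schwarz, the second term is $O(X^{7/8+\nu/2+2\varepsilon})$. ∎

## 8. Proof of Theorem 1

Shrinking $\Sigma$, assume that it fixes the sign of the discriminant and prescribes an inert prime $p_0\ge5$. Let $\theta_0$ be the indicator of the forms irreducible modulo $p_0$. Fix a nonzero $\Psi\ge0$ supported in $[\frac12,1]$, and define
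$$\mathbf E\,\phi=\frac1{c_1\widetilde\Psi(1)X}\sum_f^\pm\theta_0(f)\phi(f)\Psi\Big(\frac{|\Delta(f)|}X\Big),\qquad\|\phi\|_r=(\mathbf E|\phi|^r)^{1/r}.$$
Let $\Omega$ be the set of $f_K$ with $K\in\mathcal F_\Sigma$ good and $X/2\le D_K\le X$.

Let $\vartheta$ be a fixed invariant product function supported where $\theta_0=1$, and let $\theta$ be as in §3. Apply (2.2) with $c$ close to $1$. The $\mathcal B$-term vanishes, and (2.1), (2.3) and (2.4) give
$$\mathbf E(\vartheta\theta\lambda_n)=\mathcal A(\vartheta\theta\lambda_n)+O_\vartheta\big(q^C(X^{-1/6}n^{-1/3}+X^{-1}n^{1+\varepsilon})\big).\tag{8.1}$$

Throughout, $J$ is a large integer and $X$ is large in terms of $J$. Implied constants may depend on $\Sigma$ but not on $J$.

### 8.1. Mollifiers

Put $y_i=X^{e^{-i}}$. *Block $i$* is the set of primes $p\ge5$ in $(y_{i+1},y_i]$. The sum of $1/p$ over a block is $O(1)$.

Let $\nu_p(f)=\log(1+\lambda_p(f)/\sqrt p)$ if $p\nmid f$, and $\nu_p(f)=0$ otherwise, so that $|\nu_p|\le1$. Define
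$$P_i=\sum_{p\text{ in block }i}\nu_p,\qquad M_i(a)=\sum_{k=0}^{2i}\frac{(-aP_i)^k}{k!},\qquad\mathcal M_j=\prod_{i\ge j}M_i(1).$$
For $E(x)=\sum_{k\le2i}x^k/k!$, the derivative of $E(x)E(-x)$ is $x^{2i}(E(x)-E(-x))/(2i)!$. This is nonnegative for $x\ge0$. Hence, for real $a$,
$$M_i(a)>0,\qquad M_i(a)M_i(-a)\ge1.\tag{8.2}$$

Put $q_j=X^{6je^{-j}}\ge\prod_{i\ge j}y_i^{2i}$. Consider a product over $i\ge j$ having at most three factors $M_i(a)$, $|a|\le1$, for each $i$. It is a linear combination of functions $\theta$ as in §3. Their moduli are at most $q_j^3$, and the absolute values of the coefficients sum to at most $q_j^3$.

Under $\mathcal A$, different primes are independent. For bounded real $a$, $0\le k\le2$ and $\Re z_h\ge-1/\log p$, Taylor expansion and (2.3) give
$$\begin{aligned}&\mathcal A_p\Big(e^{-a\nu_p}\prod_{h=1}^k(1+\lambda_pp^{-1/2-z_h})\Big)\\&\qquad=1+\frac1p\Big(\frac{a(a+1)}2-a\sum_{h=1}^kp^{-z_h}+1_{k=2}\,p^{-z_1-z_2}\Big)+O(p^{-3/2}).\end{aligned}\tag{8.3}$$
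For $|a|\le1$ we have $|M_i(a)-e^{-aP_i}|\le4^{-i}e^{2|P_i|}$. Use $e^{c|P_i|}\le e^{cP_i}+e^{-cP_i}$, Cauchy–Schwarz and (8.3). This gives the following *truncation principle*: in the mean over block $i$ of at most three factors $M_i(a)$ and at most two Euler products as in (8.3), replacing each $M_i(a)$ by $e^{-aP_i}$ costs $O(4^{-i})$. The same holds if an indicator function is inserted.

### 8.2. Three estimates

Let $C_2\ge1$ be a large absolute constant. Put
$$H_j=C_2\log q_j\asymp je^{-j}\log X,\qquad J^*=\lfloor\tfrac{19}{20}\log\log X\rfloor,$$
so that $H_{J^*}\asymp(\log X)^{1/20}\ell$.

Fix a smooth $\varphi:\mathbb R\to[0,1]$ with $\varphi=0$ on $(-\infty,1]$ and $\varphi=1$ on $[2,\infty)$. For $k=0,1$ and $J\le j\le J^*$, let $w_{k,j}(x)=x^k\varphi(x/H_j)$. Writing $\widehat w(z)=\int_0^\infty w(x)e^{-xz}dx$, put
$$S_{k,j}(f)=\int_0^\infty w_{k,j}(x)B_f(U-x)\,dx=\int_{(2)}L^\flat(\tfrac12+z,f)G(z)e^{Uz}\widehat w_{k,j}(z)\,dz.$$
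The function $\widehat w_{k,j}(z)-z^{-k-1}$ is entire. For $\Re z\ge-1/H_j$ and every $b$, integration by parts gives
$$\widehat w_{k,j}(z)\ll_b\frac{|z|^{-k-1}}{(1+H_j|z|)^{b}},\qquad(\widehat w_{k,j}-\widehat w_{k,j-1})(z)\ll_b\frac{H_j^{k+1}}{(1+H_j|z|)^{b}}.\tag{8.4}$$

**Lemma 9.** *For $k=0,1$ and $J<j\le J^*$:*

(a) $\|\mathcal M_J/\mathcal M_j\|_{3/4}\ll e^{7(j-J)/8}$ *and* $\|\mathcal M_J\|_{3/4}\ll(\log X)^{7/8}$.

(b) $\|S_{k,J}\mathcal M_J\|_2\ll e^{J/2}(\log X)^k$ *and* $\|(S_{k,j}-S_{k,j-1})\mathcal M_j\|_2\ll jH_j^k$.

(c) $\mathbf E(1_\Omega S_{1,J}\mathcal M_J)\ge c\log X$, *with $c>0$ independent of $J$.*

*Proof.* (a) Take products over $J\le i<j$. By (8.2) and Hölder's inequality,
$$\mathbf E\prod M_i(1)^{3/4}\le\Big(\mathbf E\prod M_i(1)M_i(-\tfrac14)\Big)^{3/4}\Big(\mathbf E\prod M_i(\tfrac14)^3\Big)^{1/4}.$$
By (8.1) with $n=1$, and since $\theta_0\le1$, each mean on the right is at most the corresponding $\mathcal A$-mean plus $o(1)$. By truncation and (8.3) with $a=\frac34$, each $\mathcal A$-mean is
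$$\ll\prod_{y_j<p\le y_J}\Big(1+\frac{21}{32p}\Big)\ll e^{21(j-J)/32}.$$
This gives the first bound. Using all $i\ge J$ gives the second.

(b) Let $w$ be $w_{k,J}$, in which case put $j=J$, or let $w=w_{k,j}-w_{k,j-1}$. Let $S$ be the corresponding function of $f$. In both cases $w$ is supported in $x\ge H_j$. The range $x>\log X$ changes $S\mathcal M_j$ by $o(1)$ uniformly on $V(\widehat{\mathbb Z})$, so it may be removed and restored.

Expand $\mathcal M_j^2$ and apply Proposition 6 with $t=0$ and $N=\sqrt Xe^{-H_j}$. The $\mathcal B$-term vanishes because of $\theta_0$. The total error is $O(q_j^C(\log X)^5e^{-H_j/3})$. If $C_2$ is large enough, this is $o(1)$ uniformly for $j\le J^*$. Hence
$$\|S\mathcal M_j\|_2\le\mathcal A(S^2\mathcal M_j^2)^{1/2}+o(1).$$

Now $\mathcal A(S^2\mathcal M_j^2)$ is the integral of
$$\Pi(z_1,z_2)=\mathcal A\big(\mathcal M_j^2L^\flat(\tfrac12+z_1)L^\flat(\tfrac12+z_2)\big)$$
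against $\prod_hG(z_h)e^{Uz_h}\widehat w(z_h)$. Move to $\Re z_h=1/\log X$, and put $Z=|z_1|+|z_2|$. We use
$$\sum_{p\le y}\frac{\min(1,Z\log p)}p\le\log(1+Z\log y)+O(1).$$
For two Euler factors and $a=2$, the bracket in (8.3) is $O(\min(1,Z\log p))$. By truncation, the blocks therefore contribute $O((1+Z\log y_j)^C)$ to $\Pi$. The primes $p>y_j$ contribute $\ll|\zeta(1+z_1+z_2)|\prod_{p\le y_j}|1-p^{-1-z_1-z_2}|$. By Mertens' theorem,
$$\Pi(z_1,z_2)\ll\frac{(1+Z\log y_j)^C}{|z_1+z_2|\log y_j}.$$
Since $H_j\ge\log y_j$, the decay in (8.4) absorbs the numerator.

For $w=w_{k,J}$, the integral is $\ll(\log X)^{2k+1}/\log y_J=e^J(\log X)^{2k}$. For the difference, it is
$$\ll\frac{H_j^{2k+1}}{\log y_j}\log\Big(2+\frac{\log X}{H_j}\Big)\ll j^2H_j^{2k}.$$

(c) Let $Q$ be a constant exceeding every prime at which $\Sigma$ imposes a condition. Let $\vartheta$ be the indicator of the forms that are maximal and satisfy $\Sigma_p$ at every $p\le Q$. This is a congruence condition of fixed modulus, and it implies $\theta_0=1$.

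We have $S_{1,J}=\sum_n a_n\lambda_n/\sqrt n$, with $a_n\ll\log X$ and $a_n\ll_b(\sqrt X/n)^b$ for every $b\ge1$. So (8.1) gives
$$\mathbf E(\vartheta S_{1,J}\mathcal M_J)=\int_{(2)}\Pi(z)G(z)e^{Uz}\widehat w_{1,J}(z)\,dz+O_Q(q_J^CX^{-1/12+\varepsilon}),$$
where now $\Pi(z)=\mathcal A(\vartheta\mathcal M_JL^\flat(\frac12+z))$. The error is $o(1)$ because $J$ is large.

For $p>y_J$, the local factor of $\Pi$ is $1+p^{-3/2-z}$. Nonmaximal forms have density $O(p^{-2})$, so (8.3) with $a=k=1$ remains valid with $\vartheta_p$ inserted, uniformly in $Q$. As in (b), $\Pi(z)$ is holomorphic and $O((1+|z|\log y_J)^C)$ for $\Re z\ge-1/\log y_J$. In particular $\Pi'(0)\ll\log y_J$.

At $z=0$ the untruncated local factors are positive and equal to $1+O(p^{-3/2})$. The truncation errors sum to $O(4^{-J})$. So $\Pi(0)\ge8c$ for some $c>0$ independent of $J$ and $Q$.

Shifting to $\Re z=-1/H_J$ and using (8.4), we obtain
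$$\mathbf E(\vartheta S_{1,J}\mathcal M_J)=\Pi(0)U+O(H_J)\ge2c\log X.$$
By (2.4) and (2.6), the forms with $\vartheta=1$ lying outside $\Omega$ have measure $O(Q^{-1/2}+X^{-3/4})$. By Cauchy–Schwarz and (b), they contribute at most $c\log X$ in absolute value, once $Q$ is large in terms of $J$. ∎

### 8.3. Conclusion

On $\Omega$, Lemma 8 gives
$$\frac{L(\frac12,K)\,\mathcal M_J}{e_K\log X}=\mathcal Y+\mathcal Y',\qquad\mathcal Y=\frac{S_{1,J}\mathcal M_J}{\log X},\qquad\mathcal Y'=\frac{(S_1-S_{1,J}+b_KS_0+r_K)\mathcal M_J}{\log X}.$$
We claim that
$$\|1_\Omega\mathcal Y'\|_{6/11}\ll J^2e^{-J}.\tag{8.5}$$
Write
$$S_k=S_{k,J}+\sum_{J<j\le J^*}(S_{k,j}-S_{k,j-1})+(S_k-S_{k,J^*}).$$
Since $\frac{11}6=\frac12+\frac43$, Hölder's inequality and Lemma 9 give
$$\|(S_{k,j}-S_{k,j-1})\mathcal M_J\|_{6/11}\le\|(S_{k,j}-S_{k,j-1})\mathcal M_j\|_2\,\|\mathcal M_J/\mathcal M_j\|_{3/4}\ll jH_j^ke^{7(j-J)/8}.$$
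For $k=1$ this is $O(j^2e^{-J}e^{-(j-J)/8}\log X)$. The quantity $\mathbf E|\cdot|^{6/11}$ is subadditive, so these terms contribute $O(J^2e^{-J})$ to (8.5).

The terms with $k=0$, together with $S_{0,J}$, contribute $O((\log X)^{-1/8}\ell^C)$. This includes the factor $b_K$.

Finally, $S_k-S_{k,J^*}$ is an integral over $0\le x\le2H_{J^*}$. By Lemma 8 and Minkowski's inequality, it and $r_K$ have $L^2$-norm $O((\log X)^{1/10}\ell^C)$ on $\Omega$. By Hölder's inequality and Lemma 9(a), they contribute
$$\ll(\log X)^{1/10+7/8-1}\ell^C=o(1).$$
This proves (8.5).

Split $\Omega=\Omega^+\cup\Omega^-$ according as $L(\frac12,K)>0$ or $L(\frac12,K)\le0$. Since $\mathcal M_J$ and $e_K$ are positive, on $\Omega^-$ we have $\mathcal Y\le|\mathcal Y'|$, and hence $\mathcal Y\le|\mathcal Y'|^{3/8}|\mathcal Y|^{5/8}$. As $\frac38\cdot\frac{11}6+\frac58\cdot\frac12=1$, Hölder's inequality gives
$$\mathbf E(1_{\Omega^-}\mathcal Y)\le\|1_\Omega\mathcal Y'\|_{6/11}^{3/8}\,\|\mathcal Y\|_2^{5/8}\ll(J^2e^{-J})^{3/8}e^{5J/16}=J^{3/4}e^{-J/16}.$$

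Fix $J$ so large that this is at most $c/2$. By Lemma 9(c), $\mathbf E(1_{\Omega^+}\mathcal Y)\ge c/2$. Cauchy–Schwarz and Lemma 9(b) then give $\mathbf E\,1_{\Omega^+}\gg e^{-J}$.

So for all large $X$, there are $\gg_\Sigma X$ fields in $\mathcal F_\Sigma(X)$ with $L(\frac12,K)>0$. Only $O(X^{1/2})$ of them are Galois, by Cohn's count of cyclic cubic fields. This proves Theorem 1. ∎
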